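\documentclass{amsproc}

\usepackage{amssymb, amsmath, mathrsfs}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon\!}
\newcommand{\smin}{\smallsetminus}
\newcommand{\map}{\textup{map}}
\newcommand{\homeo}{\textup{homeo}}
\newcommand{\diff}{\textup{diff}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\aut}{\textup{aut}}
\newcommand{\holim}{\textup{holim}}
\newcommand{\config}{\mathsf{con}}
\newcommand{\Conf}{\textup{Conf}}
\newcommand{\TOP}{\textup{TOP}}
\newcommand{\GC}{\textup{GC}}
\newcommand{\GW}{\textup{GW}}
\newcommand{\MC}{\textup{MC}}
\newcommand{\Br}{\textup{Br}}
\newcommand{\Quad}{\textup{Quad}}
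\newcommand{\Tor}{\textup{Tor}}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bB}{\mathbf B}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{Configuration spaces and automorphisms of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57S05; Secondary 55R80, 57R40, 57K45, 18G85}

\begin{abstract}
Let $M=P\times D^3$ have even dimension at least $6$, where $P$ is compact, aspherical and parallelizable with nonempty
boundary. We determine all higher rational homotopy groups of the classifying space of framed diffeomorphisms of $M$.
One summand is the hermitian $K$-theory of the group ring. The other is a graph homology with coefficients in spaces of
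maps from graphs to $M$, and it is detected by integrals over configuration spaces. For a solid torus these integrals
compute the rational homotopy groups of the homeomorphism group. As a consequence we obtain the rational homotopy groups,
at the unknot, of the space of long knots of codimension two.
\end{abstract}

\maketitle

\section{Introduction}

The ordered configuration spaces of a manifold $M$, together with the ways in which points can be forgotten or made to
collide, form the \emph{configuration category} $\config(M)$. Dwyer and Andrade asked how well the homotopy automorphisms
of $\config(M)$ approximate the homeomorphisms of $M$. Weiss \cite{WeissCon} answered a weak form of the question, as a
step in his work on Pontryagin classes \cite{WeissPont}. Krannich and Kupers \cite{KK} later showed that the approximation
is not an equivalence for $M=\RR^d$ and $d\ge3$. Behind the question stands a more basic one. Which families of
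automorphisms of $M$ can be detected by configurations of points, and which other families are there?

We answer this, rationally and with no upper bound on the degree, for a class of manifolds with infinite fundamental
group. Throughout, $d=2n\ge 6$ and $P$ is a compact connected aspherical parallelizable manifold of dimension $d-3$ with
nonempty boundary. Put
\[ \pi=\pi_1P, \qquad M=P\times D^3 . \]
Examples are the solid torus, the products $T^m\times D^{d-m}$ for $m\le d-4$, and thickenings of any finite aspherical
complex of dimension at most $n-2$. We frame $M$ by means of an immersion $P\to\RR^{d-3}$. Let $\sM$ be the base point
component of the classifying space for smooth $M$-bundles with a vertical framing, standard near the boundary.

Let $\Gamma$ range over the finite connected graphs whose vertices have valence at least~$3$. Take the chains on
$\map(\Gamma,M)$, shift them up by $(d-1)|E|-d|V|$ where $E$ and $V$ are the sets of edges and vertices, and divide by the
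automorphisms of $\Gamma$, treating the edges as odd. The sum over all $\Gamma$, with the additional differential which
splits a vertex, is a chain complex $\GC_d(\pi)$ of real vector spaces. Let $U$ be the stable automorphism group of
hyperbolic $(-1)^n$-quadratic forms over $\ZZ[\pi]$, and let $\GW_i(\ZZ[\pi])=\pi_i(BU^+)$.

\smallskip
Theorem~\ref{thm-main}. \emph{For every $i\ge2$ there is an isomorphism
\[ \pi_i(\sM)\otimes\RR~\cong~H_i(\GC_d(\pi))~\oplus~\GW_{i+1}(\ZZ[\pi])\otimes\RR \]
whose first component is given by integrals over configuration spaces.}

\smallskip
For the solid torus the answer is combinatorial. Let $\sB$ be the complex spanned by triples $(\Gamma,c,o)$, where
$c\in H^1(\Gamma;\ZZ)$ and $o$ is an orientation of $\RR^E$, modulo isomorphism and $(\Gamma,c,-o)=-(\Gamma,c,o)$. The
degree is $(d-1)|E|-d|V|$ and the differential splits a vertex. Let $\sB'$ be the summand where $c\ne0$.

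\smallskip
Theorem~\ref{thm-torus}. \emph{For every $i\ge3$, configuration space integrals induce an isomorphism
\[ \pi_i\big(B\homeo_\partial(S^1\times D^{d-1})\big)\otimes\RR~\cong~H_i(\sB')\oplus H_{i-1}(\sB') . \]}

\smallskip
Corollary~\ref{cor-knots}. \emph{For every $i\ge3$, with the unknot as base point,
\[ \pi_i\big(\emb_\partial(D^{d-2},D^d)\big)\otimes\RR~\cong~H_i(\sB')\oplus H_{i-1}(\sB)\oplus
\begin{cases}\RR & \text{if $i\ge d$ and $4\mid i+d$,}\\ 0&\text{otherwise.}\end{cases} \]}

\smallskip
The groups in theorem~\ref{thm-torus} are infinite dimensional for $i=j(d-3)$ and $i=j(d-3)+1$, for every $j\ge1$. They
split off from the homotopy groups of $B\homeo(X)$ for every closed orientable hyperbolic $d$-manifold $X$. See
section~\ref{subsec-nonzero}.

\medskip
Farrell and Hsiang \cite{FH} studied automorphisms of aspherical manifolds rationally in the concordance stable range,
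which is known to extend to about $d/3$. For solid tori, Budney and Gabai \cite{BG} and Watanabe \cite{Watanabe} found
infinitely many independent classes in degree $d-3$. Bustamante and Randal-Williams \cite{BRW} pushed the computation to
about $d/2$. Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM} recently reached degree $d-3$, for solid tori and for long
knots, and in odd dimensions they reached $d-4$. Our results agree with theirs where both apply. Further infinite
dimensional homotopy groups of spaces of long knots were found by Irikura \cite{Irikura}. For trivial $\pi$, the shape of
theorem~\ref{thm-main} was proposed by Randal-Williams \cite{RW} on the basis of \cite{KuRW}. The methods used for disks
rest on arithmetic groups and their algebraic representations. The point of this paper is the case of infinite $\pi$,
where those are not available.

\medskip
Here is the plan. Following Weiss \cite{WeissPont} we add copies of $S^n\times S^n$ to $M$. In section~\ref{sec-int} we
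construct integrals for families of these larger manifolds. They take values in a complex of graphs with hairs, set up in
section~\ref{sec-graphs}, and they are strictly unchanged when more copies are added. With infinitely many copies, both
sides have the same homology with coefficients in tensor powers of the middle homology group. On the geometric side this
follows from the theorem of Galatius and Randal-Williams \cite{GRW}, and on the algebraic side from a theorem of Djament
\cite{Djament}. A theorem of Djament and Vespa \cite{DV} shows that these coefficients detect equivalences. Finally
multiple disjunction \cite{GK} recovers $\sM$ as a homotopy limit of moduli spaces of infinite genus.

The integrals go back to Kontsevich \cite{Kontsevich}. Versions with labels in a fundamental group appear in
\cite{Lescop, Watanabe}, and versions with hairs in \cite{CW, Prigge}. The cancellation of two kinds of edges in
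lemma~\ref{lem-cancel} is known for trivial $\pi$; see \cite{FNW}. Recovering a diffeomorphism group as a homotopy limit of
its stabilizations is, as far as we remember, an idea of Krannich and Kupers. We do not treat odd $d$, and we do not prove
that the integrals factor through the homotopy automorphisms of $\config(M)$.

\section{Graphs and unitary groups} \label{sec-graphs}

Homology has real coefficients unless we say otherwise, and signs follow the Koszul rule.

\subsection{Graphs with hairs}
For $0\le g\le\infty$ let $K_g$ be the orthogonal sum of $g$ hyperbolic planes, a $(-1)^n$-quadratic form over $\ZZ[\pi]$
in the sense of Wall \cite{Wall}. Let $\lambda$ be the $\pi$-invariant integral bilinear form obtained from the hermitian
form by taking the coefficient of $1$. In tensor products, $K=K_g$ stands for $K\otimes\RR$.

Let $P^+$ be an open manifold containing $P$ as a deformation retract, with universal cover $\tilde P$. For a finite set
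$V$ let $D_V$ be the chain complex of those linear forms on $\Omega^*(\tilde P)^{\otimes V}$ which depend only on the
restrictions to some compact subset of $\tilde P$. It is a resolution of $\RR$. Choose a function $\psi$ on $\tilde P$ whose
translates form a locally finite partition of unity. Then $\psi^{\otimes V}$ exhibits $D_V$ as a summand of
$\RR[\pi^V]\otimes D_V$, so that $D_V$ is projective over $\RR[\pi^V]$.

A \emph{graph} $\Gamma$ has finite sets $V$, $E$, $H$ of vertices, edges and hairs. A hair is attached to one vertex and
has a free end. Loops and multiple edges are allowed. Every vertex has valence at least $3$, hairs included. Put
\[ C(\Gamma;K)=\big(D_V\otimes\RR[\pi^E]\otimes K^{\otimes H}\big)_{\pi^V} . \]
Here $(g_v)\in\pi^V$ takes the label $\gamma$ of an edge from $u$ to $v$ to $g_u\gamma g_v^{-1}$, and the label $x$ of a
hair at $v$ to $g_vx$. Reversing an edge inverts its label. Vertices have degree $-d$, edges have degree $d-1$ and hairs
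have degree $n$. If there are no hairs, then $C(\Gamma;K)$ is a model for the shifted chains on $\map(\Gamma,M)$.

\begin{defn}
Let $\sG(K)$ be the sum of the complexes $C(\Gamma;K)_{\aut(\Gamma)}$ over all isomorphism classes of graphs, connected or
not. Its differential is the sum of
\begin{itemize}
\item[(i)] the differential of $D_V$;
\item[(ii)] all ways of splitting a vertex, where the new edge has label $1$ and the map on $D_V$ is dual to the
multiplication of forms;
\item[(iii)] all ways of joining two hairs, with labels $x$ and $y$, into an edge with label
$\sum_\gamma\lambda(x,\gamma y)\gamma$.
\end{itemize}
Let $\fg(K)[1]$ be the subcomplex of nonempty connected graphs, and $\GC_d(\pi)=\fg(0)[1]$.
\end{defn}

Joining a hair of one connected graph to a hair of another makes $\fg(K)$ a differential graded Lie algebra. The external
products $D_V\otimes D_{V'}\to D_{V\sqcup V'}$ give a quasi-isomorphism from its Chevalley--Eilenberg complex to $\sG(K)$.

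The differential and the bracket respect the \emph{weight} $w=2|E|+|H|-2|V|$. We have $|V|\le w$, and $|H|\le w+2$ for a
connected graph. So the degree of a nonempty connected graph is at least
\begin{equation}\label{eqn-degree}
 nw-|E|~\ge~(n-\tfrac32)w+\tfrac12|H|~\ge~(n-1)|H|-d+3 .
\end{equation}
The middle term shows that the degree is at least $2$, and that it is greater than $w$.

\subsection{Polynomial coefficients}
For the rest of section~\ref{sec-graphs}, $K=K_\infty$ and $G$ is a subgroup of $U=\bigcup_g\aut(K_g)$ which contains the
commutator subgroup. Let $\Br(r)$ be the sum, over the perfect matchings of $\{1,\dots,r\}$, of copies of
$\RR[\pi]^{\otimes r/2}$. Evaluating the hermitian form along every matching gives an invariant map
$K^{\otimes r}\to\Br(r)$.

\begin{prop}\label{prop-djament}
This map induces an isomorphism
\[ H_*(G;K^{\otimes r})\cong H_*(G)\otimes\Br(r). \]
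\end{prop}

\proof Let $\sA$ be the category of finitely generated free $\ZZ[\pi]$-modules, and let $\Quad(A)$ be the group of
quadratic forms on $A$. For a polynomial functor $F$ from $\sA$ to real vector spaces, Djament \cite{Djament} proves
\[ H_*(U;F(K))\cong H_*(U)\otimes\Tor_*^{\sA}(\RR[\Quad],F) . \]
The second factor is the homology of the category of nondegenerate forms with coefficients in $F$, and the isomorphism is
natural for maps of functors on that category.

Take $F(A)=A^{\otimes r}$. By the adjunction between sum and diagonal, we need Tor over $\sA^r$ of
$\RR[\Quad(A_1\oplus\dots\oplus A_r)]$ with $A_1\otimes\dots\otimes A_r$. In degrees below $m$, the functor
$A_j\otimes\RR$ has a projective resolution by the shifted reduced chains of the Eilenberg--MacLane space $K(A_j,m)$. So in
low degrees Tor is the homology of a simplicial abelian group, reduced in each of the $r$ variables and shifted down by
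$rm$. The rational homotopy of that group lies in degree $2m$. It consists of a copy of $\QQ[\pi]$ for each pair of
variables, and of terms involving one variable only. The homology is the free commutative algebra on these. In degrees
below $(r+1)m$, the monomials involving all variables are the perfect matchings, and they have degree $rm$. Thus Tor is
$\Br(r)$ in degree $0$, which settles the case $G=U$.

Modulo $G$, an element of $U$ can be replaced by one supported far out in $K_\infty$. Hence $U/G$ acts trivially on
$H_*(G;K^{\otimes r})$ and on $H_*(G)$. Comparison of Hochschild--Serre spectral sequences gives the general case. \qed

\medskip
The $3$-cycles which permute hyperbolic planes are commutators, so they belong to $G$. Call a real $G$-module
\emph{smooth} if each of its elements is fixed by the pointwise stabilizer of some $K_g$. Call it \emph{polynomial} if, for
some $c$, it is annihilated by $(1-\sigma_1)\cdots(1-\sigma_c)$ for all pairwise disjoint $3$-cycles
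$\sigma_1,\dots,\sigma_c$. Both properties pass to subquotients.

\begin{prop}\label{prop-detect}
If $W$ is a nonzero smooth polynomial $G$-module, then $(W\otimes K^{\otimes r})_G\ne0$ for some $r$.
\end{prop}

\proof Every nondegenerate form $A$ embeds in $K$, and $G$ acts transitively on the embeddings. Let $F(A)\subset W$ be the
subspace fixed by the pointwise stabilizer of $A$. This is a functor on nondegenerate forms and isometric embeddings, and
$W$ is the union of the $F(K_g)$.

We work modulo functors which vanish in the colimit, as in \cite{DV}. Then the difference functors
$\delta_AF=\textup{coker}[F\to F(-\oplus A)]$ are exact, and $F$ has degree $<c$ if its $c$-fold differences vanish. It
suffices to test this with hyperbolic planes. Let $v\in F(K_{g+c})$ and let $\sigma_j$ permute plane number $g+j$ with two
new planes. The relation $\prod(1-\sigma_j)v=0$ shows that $v$ vanishes in the $c$-fold difference after stabilization.
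So $F$ has a finite degree $s$. Since coinvariants are right exact, we may assume by induction that $F$ has no nonzero
quotient of degree $<s$.

The main theorem of \cite{DV} says that, modulo functors of degree $<s$, the functors of degree $\le s$ on nondegenerate
forms are equivalent to those on the underlying category $\sA$. So modulo degree $<s$, our $F$ is isomorphic to
$F'(A)=A^{\otimes s}\otimes_{\pi\wr\Sigma_s}L$ for some module $L$.

The functor $F'$ has no nonzero subobject of degree $<s$. Indeed, let $0\ne v\in F'(A)$. Apply the isometric embedding
$x\mapsto x+j_1(x)+\dots+j_s(x)$, where the $j_t$ identify the module $A$ with Lagrangians in $s$ new hyperbolic summands.
The image of the result in the $s$-fold difference is the full polarization of $v$, which is nonzero.

The isomorphism is therefore represented by a nonzero $G$-map $W\to F'(K)$. The hermitian form gives an invariant pairing
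$F'(K)\otimes K^{\otimes s}\to L$ which is nondegenerate in the first variable. Hence $(W\otimes K^{\otimes s})_G\neq0$. \qed

\subsection{Coinvariants of the graph complex}
Let $\sP(r)$ be the sum, over the partitions of $\{1,\dots,r\}$ into blocks $\beta$ of size at least $2$, of the vector
spaces $\bigotimes_\beta\RR[\pi^\beta/\pi]$. A block has degree $n(|\beta|-2)$.

By proposition~\ref{prop-djament}, the complex $(\sG(K)\otimes K^{\otimes r})_G$ is spanned by graphs in which the hairs
and $r$ further legs are matched in pairs, with labels in $\pi$. Call a matched pair of hairs a \emph{dashed edge}. A graph
with no edges, ordinary or dashed, determines a partition of the legs. Its vertices give the blocks of size at least $3$,
and the legs matched with each other give the blocks of size $2$. Projection to such graphs and the augmentation of $D_V$
define a chain map
\begin{equation}\label{eqn-proj}
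(\sG(K)\otimes K^{\otimes r})_G\lra\sP(r) .
\end{equation}

\begin{lem}\label{lem-cancel}
The map \eqref{eqn-proj} is a quasi-isomorphism.
\end{lem}

\proof Filter by the number of vertices; the filtration is finite in each weight. This removes part (ii) of the
differential. On coinvariants, part (iii) turns a dashed edge into an ordinary edge with the same label. The graphs which
differ only in the choice of dashed edges therefore form a cube of isomorphisms, whose total complex is acyclic if there
is at least one edge. For graphs with no edges, $\pi^V$ acts freely on the labels, so $D_V$ can be replaced by $\RR$. \qed

\section{Moduli spaces of infinite genus} \label{sec-moduli}

\subsection{Stabilization} \label{subsec-stab}
The immersion gives $P$ a flat structure. Fix $k\ge1$. Attach $k$ disjoint Euclidean strips $[0,\infty)\times D^{d-4}$ to
$\partial P$, and then an open collar of uniform width. We take the result as $P^+$, and we write points of
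$P^+\times\RR^3$ as $x=(x',x'')$.

In each strip choose an evenly spaced sequence of disjoint balls. Their products with $\frac12D^3$ are the \emph{sites}.
Form the connected sum with $S^n\times S^n$ in every site and call the result $N^+$. The flat framing does not extend over
these summands, because of their Euler characteristic, so we push the obstruction to infinity. From each site draw a ray
in $P^+\times\{0\}$ which leaves the strip sideways, and twist the framing in a thin tube about that ray, the \emph{tail}.
Now the framing extends. We choose it so that the two core spheres of each summand have the framing of a standard
$S^n\times D^n\subset\RR^d$.

For $T\subset\{1,\dots,k\}$ let $Q_{T,g}$ be the union of $P$ and of the initial segments of the strips in $T$ which
contain $g$ balls. The \emph{core} $N_{T,g}$ is the part of $N^+$ over $Q_{T,g}\times D^3$. It is the boundary connected sum
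of $M$ with $g|T|$ punctured copies of $S^n\times S^n$. The $n$-th homology group of its universal cover is a hyperbolic
quadratic form $K_{T,g}$. Let $\sM_{T,g}$ be the base point component of the classifying space for framed
$N_{T,g}$-bundles, standard near the boundary. Let $\sM_T$ and $K_T$ be the unions over $g$. In particular
$\sM_\emptyset=\sM$. The space of maps $N_{T,g}\to P^+$ which are standard on the boundary is contractible, so our bundles
come with fiberwise universal covers.

For the rest of section~\ref{sec-moduli} we fix $T\ne\emptyset$, and write $N_g$, $\sM_g$, $K_g$ and $K$ for $N_{T,g}$,
$\sM_{T,g}$, $K_{T,g}$ and $K_T$. Let $\Pi_g=\pi_1\sM_g$, and let $G_g$ and $J_g$ be the image and kernel of
$\Pi_g\to\aut(K_g)$. Let $Y_g\to\sM_g$ be the covering space with deck group $G_g$. The unions over $g$ are $G$ and
$Y_T$.

\begin{lem}\label{lem-image}
The group $G$ contains $[U,U]$. Every element of $G$ which fixes $K_g$ pointwise is realized by a framed diffeomorphism
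supported away from a shrunken copy of $N_g$.
\end{lem}

\proof Let $W\subset N_g$ be the boundary connected sum of the punctured summands. By the Whitney trick
\cite[Ch.~5]{Wall}, any $u\in\aut(K_g)$ is induced by a framed embedding $e\co W\to N_g$. In $N_{2g}$, interchange $e(W)$ with
the new copy of $W$, and then interchange the two standard copies. This realizes $u\oplus u^{-1}$, and such elements
generate a group containing $[U,U]$.

These diffeomorphisms preserve the framing up to an element of $\pi_d\textup{SO}(d)$. On the group of all
diffeomorphisms with that property, the defect is a homomorphism to an abelian group. Since $[U,U]$ is perfect, it is
contained in $G$.

After shrinking $N_g$ in the direction of $D^3$, its complement in $N_{g+h}$ contains a copy of $N_h$. As $h\to\infty$, the
framed diffeomorphisms of these copies realize the commutator subgroup of the stabilizer of $K_g$ in $U$. They have the same
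image as $G$ in $U/[U,U]$. This proves the second claim. \qed

\subsection{Twisted homology}
Let $\tilde\sN\to\sM_T$ be the fiberwise universal cover of the universal bundle. Elements $x\in K$ have fiberwise
Poincar\'e duals $x^\vee$, and the fiber integral of $x_1^\vee\cdots x_s^\vee$ defines
\[ \kappa_s\in H^{n(s-2)}\big(\sM_T;(K^{\otimes s})^*\big) . \]
Up to sign, $\kappa_2$ is $\lambda$. Given a partition and a coset $(\gamma_j)\in\pi^\beta/\pi$ for each block, evaluate
$\kappa_{|\beta|}$ on $(\gamma_jx_j)_{j\in\beta}$ and multiply over the blocks. This defines
\begin{equation}\label{eqn-kappa}
H_*(\sM_T;K^{\otimes r})\lra\sP(r) .
\end{equation}

\begin{prop}\label{prop-twisted}
The map \eqref{eqn-kappa} is an isomorphism for all $r\geq 0$. In particular $\sM_T$ is rationally acyclic.
\end{prop}

\proof We use the following theorem \cite{GRW}. Let $N$ be a compact $d$-manifold with nonempty boundary and an
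$n$-connected $\theta$-structure. After stabilization with infinitely many copies of $S^n\times S^n$, the moduli space of
$\theta$-manifolds like $N$ has the homology of a component of $\Omega^\infty MT\theta$. For us a $\theta$-structure is a
framing together with a map to $P$. Then $MT\theta=\Sigma^{-d}\Sigma^\infty P_+$ has no rational homotopy in positive
degrees.

Let $\Conf_j\to\sM_T$ be the bundle of ordered configuration spaces. Its $\pi^j$-cover is the homotopy fiber of
$\Conf_j\to P^j$. That is the stabilized moduli space of $\theta$-manifolds obtained from $N_g$ by deleting $j$ disks. So it
is rationally acyclic.

Stratify the fiberwise power $\tilde\sN^r$ by recording which coordinates differ by which deck transformations. The
strata are indexed by a partition of $\{1,\dots,r\}$, with singletons allowed, and a coset for each block. A stratum with
$j$ blocks is a copy of the $\pi^j$-cover of $\Conf_j$, with trivial normal bundle of rank $d(r-j)$. The spectral sequence
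of the stratification is concentrated in even degrees. So $H_*(\tilde\sN^r)$ has a basis indexed by the strata, and the
coordinates are the intersection numbers with their closures.

A section near the boundary splits the fiberwise chains of $\tilde\sN$ as $\RR\oplus K[n]$. If $\{t\}$ is a block, then the
intersection number factors through forgetting the $t$-th coordinate. So it vanishes on the summands which have $K[n]$ in
place $t$. If $t$ lies in a larger block, then the intersection number vanishes on the summands which have $\RR$ in place
$t$, because the section can be pushed off the other coordinates. Hence the homology of the summand $K[n]^{\otimes r}$ has a
basis indexed by the strata with no singletons. By Poincar\'e duality the intersection numbers are the components of
\eqref{eqn-kappa}. \qed

\subsection{Nilpotence}
Call a sequence of $\Pi_g$-modules \emph{tame} if the following holds for some $c$ independent of $g$. Each module has a
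filtration of length at most $c$ whose quotients are $G_g$-modules, and these are rationally annihilated by every product
of $c$ operators $1-\sigma$ with disjoint $3$-cycles $\sigma$. The last condition bounds the supports of the characters
of $(\ZZ/3)^m$ which can occur. So tameness is preserved by subquotients, extensions, tensor products and Tor. By the
usual Serre class argument, the homology groups of simply connected spaces with an action of $\Pi_g$ are tame if and only
if their homotopy groups are.

\begin{lem}\label{lem-nilp}
The space $Y_T$ is nilpotent, and each $H_q(Y_T)$ is a smooth polynomial $G$-module.
\end{lem}

\proof Smoothness follows from lemma~\ref{lem-image}. For the rest we show that $\pi_i\sM_g$ is tame for $i\ge2$, and that
$J_g$ has an invariant series of bounded length with tame abelian quotients. The Postnikov tower of $Y_g$ then gives the
result. The method is that of \cite{DZ} and \cite{KuRWalg}.

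Write $N=N_g$ and view $D^3$ as a cube. Let $C$ be a thin collar of the top face of $N$, and let $\partial_0N$ be the rest
of the boundary. Let $\sE$ be the monoid of framed embeddings $N\to N$ relative to $\partial_0N$. By isotopy extension, the
kernel of $\pi_i\sM_g\to\pi_{i-1}\sE$ comes from families supported in $C$. Elements of $\Pi_g$ can be supported away from
$C$, so they act trivially on that kernel. It remains to study the conjugation action on $\pi_*\sE$.

The manifold $N$ is obtained from a collar of $\partial_0N$ by attaching $n$-handles. So the map from $\sE$ to stage $l$ of
its embedding calculus tower is $(l(n-2)-n+1)$-connected \cite{GW, GK}. That stage is the monoid of derived endomorphisms
of a presheaf $F$. This is defined on framed disjoint unions of the collar with $j\le l$ disks, and its values are the
configuration spaces $\Conf_j(N)$; see \cite{BW}. Let $F_m$ be the $m$-th Postnikov section of $F$. Then $\map(F,F_1)$ is the
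space of maps $N\to P$ relative to $\partial_0N$, which is contractible. The fiber of
\[ \map(F,F_m)\lra\map(F,F_{m-1}) \]
over the projection has homotopy groups $H^{m-i}(F;\pi_m)$. Here $\pi_m$ is the coefficient system formed by the groups
$\pi_m\Conf_j(N)$.

These cohomology groups are tame. Indeed the universal cover of $\Conf_j(N)$ is an iterated fibration, and the fibers are
obtained from $\tilde N$ by deleting finitely many orbits. The homology of such a fiber is $K_g$ in degree $n$ and has
trivial action in the other degrees. So the homology and homotopy groups of the cover are tame. Now use the description of
the layers in \cite{WeissEmb} and Poincar\'e duality. They assemble $H^*(F;\pi_m)$ from the homology of the manifolds
$\Conf_j(N)/\Sigma_j$, relative to the configurations which meet $C$, with coefficients in subquotients of $\pi_m$. So
$H^*(F;\pi_m)$ is tame, and it vanishes above degree $ld$. This settles $\pi_i\sE$ for $i\ge1$.

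Finally filter $J_g$ by the subgroups which act as the identity on $F_m$. The filtration reaches the central kernel above
after a bounded number of steps. Its $m$-th quotient is a subquotient of $H^m(F;\pi_m)$ with the composition law
$x\circ y=x+y+\bar x_*(y)$, where $1+\bar x$ is the induced automorphism of $\pi_m$. Since $J_g$ acts nilpotently on $\pi_m$,
there is an invariant filtration of $\pi_m$ of bounded length which is lowered by all these $\bar x$. On the quotients of
the induced filtration of $H^m(F;\pi_m)$, composition is addition. \qed

\section{Configuration space integrals} \label{sec-int}

Fix a bound $w_0$ on the weight, and a number $\varepsilon>0$. We take $w_0\varepsilon$ small compared with all distances
that were fixed in section~\ref{subsec-stab}. From now on $\fg(K)$ denotes the quotient by the graphs of weight $>w_0$, and
$\sG(K)$ the quotient by the graphs with a component of weight $>w_0$. By \eqref{eqn-degree} this changes nothing in
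degrees $\le w_0$.

\subsection{Propagators}
Let $\tau$ be a rotation invariant form of top degree on $\RR^{d-3}$, with integral $1$ and support in the ball of radius
$\varepsilon$. Let $\upsilon$ be the unit volume form of $S^2$, pulled back to $\RR^3\smin0$. Choose a smooth function
$\rho\co(0,\infty)\to(0,1]$ with $\rho(t)=t$ near $0$ and $\rho(t)=1$ for $t\ge1$. Then
\[ \omega_0(z',z'')=\tau\big(z'/\rho(|z''|)\big)\wedge\upsilon(z'') \]
extends by zero to a closed $(d-1)$-form on $\RR^d\smin0$, invariant under $z\mapsto-z$. Near the origin it is pulled back
from a form $\nu$ on $S^{d-1}$ with integral $1$.

Next choose a smooth function $\langle u\rangle\ge\max(|u|,1)$ on $\RR^3$ which is at most $2$ for $|u|\le2$ and equals $|u|$
for $|u|\ge2$. Choose a cutoff function $\chi\co[0,\infty)\to[0,1]$ which is $1$ on $[0,2]$ and $0$ on $[4,\infty)$. Put
\[ \delta(u,v)=\chi\big(|v|/\langle u\rangle\big)\,u-\chi\big(|u|/\langle v\rangle\big)\,v . \]
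This equals $u-v$ near the diagonal and is nonzero off the diagonal. It equals $u$ if $|u|\ge4\langle v\rangle$. It is
homogeneous of degree $1$ where $|u|,|v|\ge2$. The \emph{standard propagator} on $\tilde P\times\RR^3$ is
\[ \omega^{\textup{st}}(x,y)=\omega_0\big(x'-y',\delta(x'',y'')\big) , \]
taken to be zero unless $x'$ and $y'$ are within distance $\varepsilon$.

For a framed manifold $N$ over $P^+$ let $N^{[2]}=\tilde N\times_\pi\tilde N$. Its blow-up along the diagonal has boundary
$N\times S^{d-1}$. A symmetric $(d-1)$-form on the blow-up is \emph{admissible} if its boundary value is $\nu+\eta$, with
$\eta$ pulled back from $N$. The forms on the blow-up whose boundary values are pulled back from $N$ compute the
cohomology of $N^{[2]}$.

The form $\omega^{\textup{st}}$ is admissible where the framing is flat. Over a tail, twisting the framing changes $\nu$ by a
closed form which is cohomologous to a multiple of the Thom form of the ray. We can therefore add to
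$\omega^{\textup{st}}$ an exact form, supported near the tails and within distance $\varepsilon$ of the diagonal, so as to
make it admissible there. Call the result $\omega^\flat$. It is closed, and we use it only for pairs which do not lie deep
inside one site.

A \emph{system of forms} on $N^+$ consists of the following.
\begin{itemize}
\item[-] A smooth map $f=(p,f'')\co N^+\to P^+\times\RR^3$.
\item[-] A closed $n$-form $a$ with values in the local system $K$, the sum of all the hyperbolic planes. It represents the
identity of $H_n(\tilde N^+)=K$.
\item[-] An admissible form $\omega$ with $d\omega=\pm\lambda(a(x),a(y))$. The sign is universal, and we use the same sign in
part (iii) of the graph differential.
\end{itemize}
We fix a \emph{reference system} in which $f$ is the identity outside the sites and maps each site to the ball it replaces,
$a$ is supported in the sites, and $\omega=(f\times f)^*\omega^\flat$ unless both points lie in the same lift of a site. Its
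existence follows from the proof of the next lemma, applied to a single site.

Now take a bundle over a simplex $\Delta^q$ which is obtained from $\Delta^q\times N^+$ by replacing the core $N_{T,g}$ with a
family of framed manifolds, classified by a map to $Y_{T,g}$. So the middle homology of the fibers is identified with
$K$. A system of forms on this bundle is defined in the same way, using the total space. We require that $f$ and $a$ agree
with the reference system outside the core and near its boundary, and that $f$ maps the interior of the core to the
interior of $Q_{T,g}\times D^3$. Outside a compact subset of the interior of $(\text{core})^{[2]}$, we require that $\omega$ is
the reference form if both points lie in one of the other sites, and $(f\times f)^*\omega^\flat$ otherwise.

\begin{lem}\label{lem-choices}
A system of forms over $\partial\Delta^q$ extends over $\Delta^q$, for every $q\ge0$.
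\end{lem}

\proof For $f$ this holds because $P$ is aspherical. Let $N$ be the interior of the core. By Poincar\'e duality,
$H^j_c(N;K)=0$ for $j<n$, and the class of $a$ in degree $n$ is prescribed. This takes care of $a$.

The homology of $N^{[2]}$ is the sum of $H_*(\pi)$, of two copies of $(K_{T,g})_\pi$ in degree $n$, and of
$K_{T,g}\otimes_\pi K_{T,g}$ in degree $d$. So $H^j_c(N^{[2]})=0$ for $j<d$, and a class in $H^d_c(N^{[2]})$ is determined by its
values on products of $n$-cycles in $\tilde N$. Using a partition of unity, choose an admissible $\omega_1$ with the required
behavior outside a compact set and over $\partial\Delta^q$. The obstruction to correcting $\omega_1$ is the class of
$d\omega_1\mp\lambda(a(x),a(y))$ in $H_c^{d-q}(N^{[2]})$. This vanishes for $q>0$. For $q=0$, Stokes' theorem shows that the
integral of $d\omega_1$ over a product of two cycles is their intersection number, up to a universal sign. The same holds
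for $\lambda(a(x),a(y))$. \qed

\medskip
We may therefore model $Y_{T,g}$ by the simplicial set of such bundles with systems of forms. The group $G_{T,g}$ acts by
changing the identification with $K$, and with it the form $a$. The stabilization maps which increase $T$ or $g$ are
inclusions.

\subsection{The integrals}
Let $\Gamma$ be a connected graph of weight at most $w_0$. For a simplex of $Y_{T,g}$, take the fiberwise Fulton--MacPherson
compactification of the space of configurations indexed by $V$, and pass to its $\pi^V$-cover. On this we have the form
\[ \Omega_\Gamma=\sum_{\gamma\in\pi^E}\gamma\otimes\bigwedge_{e=(u,v)}\omega(x_u,\gamma_ex_v)\wedge\bigwedge_{h\in H}a(x_{v(h)}) \]
with values in $\RR[\pi^E]\otimes K^{\otimes H}$. For a loop at $v$ with label $1$ the factor is $\eta(x_v)$.

\begin{lem}\label{lem-support}
The support of $\Omega_\Gamma$ is compact modulo $\pi^V$. It lies over the $w_0\varepsilon$-neighborhood of $Q_{T,g}$. In
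particular $\Omega_\Gamma$ has values in $\RR[\pi^E]\otimes K_{T,g}^{\otimes H}$.
\end{lem}

\proof Where no vertex lies in the core, $\Omega_\Gamma$ is pulled back from a configuration space of $N^+$. Its degree exceeds
$d|V|$ by \eqref{eqn-degree}, so it vanishes. An edge moves $p(x)$ by at most $\varepsilon$ unless both ends lie in the core or
in the same site. Since $\Gamma$ is connected and $|V|\le w_0$, all vertices lie over the stated neighborhood. That
neighborhood misses the other sites.

It remains to bound $|x''_v|$. Put $R_j=2\cdot4^j$ and suppose that some vertex has $|x''|>R_{|V|}$. Then for some $j<|V|$
no vertex has $R_j<|x''|<R_{j+1}$. Let $S$ be the set of vertices outside this shell. A hair or a loop at a vertex in $S$
contributes zero. Otherwise at least $3|S|/2$ edges touch $S$, and each carries the standard propagator. Each of these
forms has a factor $\upsilon(\delta(x''_u,x''_v))$, which is $\pm\upsilon(x''_u)$ if $u\in S$ and $v\notin S$. These factors are
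pulled back from an open subset of $(\RR^3\smin0)^S/\RR_{>0}$, a manifold of dimension $3|S|-1$. Their product has degree at
least $3|S|$, so it vanishes. \qed

\medskip
Replace linear forms by linear maps to $\Omega^*(\Delta^q)$ in the definition of $D_V$. This turns $\fg=\fg(K)$ into a
simplicial differential graded Lie algebra $\fg(\Delta^\bullet)$. Let $\MC(\fg)$ be its simplicial set of Maurer--Cartan
elements. The inclusion of $\fg$ tensored with polynomial forms is a quasi-isomorphism in each weight. So by induction on the
weight, $\MC(\fg)$ is equivalent to the usual realization of $\fg$. It is simply connected with homotopy groups
$H_*(\fg[1])$. The rule $z\mapsto\int_\Delta\exp z$ is a chain map $C_*(\MC(\fg))\to\sG(K)$, the natural map to the
Chevalley--Eilenberg complex.

For forms $\alpha_v$ on $\tilde P$, let $Z_\Gamma(\bigotimes\alpha_v)$ be the fiber integral of
$\Omega_\Gamma\wedge\bigwedge_vp^*(\psi\alpha_v)(x_v)$. By lemma~\ref{lem-support} this defines an element of
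$\fg(K_{T,g})(\Delta^q)$. It does not depend on $\psi$, since we take coinvariants for $\pi^V$. Put
$Z=\sum_\Gamma Z_\Gamma/|\aut(\Gamma)|$.

\begin{prop}\label{prop-Z}
The integrals define pointed maps $Z\co Y_T\to\MC(\fg(K_T))$. They are equivariant and commute strictly with the inclusions
for $T\subset T'$.
\end{prop}

\proof Equivariance is clear. The form $\Omega_\Gamma$ does not change under stabilization, and hence neither does $Z$.
There is only one vertex in $\MC(\fg)$, for degree reasons.

For the Maurer--Cartan equation apply Stokes' theorem, which lemma~\ref{lem-support} allows. Differentiating the $\alpha_v$
gives part (i) of the differential. Differentiating a factor $\omega$ or $\eta$ cuts an edge into two hairs. This gives part
(iii) if the graph stays connected, and $\frac12[Z,Z]$ otherwise.

Consider the boundary face where the vertices in $S\subset V$ collide. The framing identifies it with a trivial bundle
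whose fiber is the compactified space of $S$-configurations in $\RR^d$ modulo translation and scaling. An edge whose lifted
ends collide restricts to $\nu+\eta$, and all other factors are pulled back from the base. So we must integrate products of
copies of $\nu$ over the fiber. For $|S|\ge3$ these integrals vanish by Kontsevich's argument \cite{Kontsevich}. A vertex
meeting at most one $\nu$ gives zero for dimension reasons. A vertex $x$ meeting exactly two, with neighbors $y$ and $z$,
gives zero by the involution $x\mapsto y+z-x$. If every vertex meets at least three, the degree is too large. For $|S|=2$
exactly one edge contributes $\nu$, and the others become loops. This is the contraction of an edge, dual to part (ii). \qed

\section{The main result}

\subsection{Infinite genus}
Put $\bB=\prod_{i\ge2}K(\GW_i(\ZZ[\pi])\otimes\QQ,\,i)$. For $T\neq\emptyset$ the group $G_T$ contains $[U,U]$, and
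$H_1(G_T;\QQ)=0$ by proposition~\ref{prop-twisted}. So $BG_T^+$ is a covering space of the H-space $BU^+$ with torsion
fundamental group, and there is a rational homology equivalence $BG_T\to\bB$. Choose one for $T=\{1,\dots,k\}$. It restricts
to one for each nonempty $T$, since the inclusions of stable unitary groups are homology equivalences.

For $T=\{1,\dots,k\}$ the composite $\sM_T\to\bB$ is nullhomotopic, because $\sM_T$ is rationally acyclic. A choice of
nullhomotopy gives compatible maps $b\co Y_T\to\Omega\bB$ for all $T$.

\begin{prop}\label{prop-stable}
For $T\ne\emptyset$, the maps $Z$ and $b$ induce isomorphisms
\[ \pi_i(Y_T)\otimes\RR\lra H_i(\fg(K_T)[1])\oplus\GW_{i+1}(\ZZ[\pi])\otimes\RR \]
for $i\geq2$ in a range which tends to infinity with $w_0$.
\end{prop}

\proof We drop $T$ from $Y$, $G$ and $K$. Let $A$ be the homotopy fiber of $BG\to\bB$ and let $\tilde A\simeq\Omega\bB$ be its
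$G$-cover. Then $G$ acts trivially on $H_*(\tilde A)$. Let $W$ be a summand of a sum of tensor powers of $K$. By
proposition~\ref{prop-djament}, the map $H_*(BG;W)\to H_*(\bB)\otimes W_G$ is an isomorphism. Since $\bB$ is simply connected,
the comparison theorem for Serre spectral sequences shows that $H_*(A;W)$ is $W_G$, concentrated in degree $0$.

The nullhomotopy lifts $\sM_T$ to $A$. Together with $Z$ this gives a map of complexes of $G$-modules
\[ \varphi\co C_*(Y)\lra\sG(K)\otimes C_*(\tilde A) . \]
Tensor with $K^{\otimes r}$ and take the homology of $G$. The source becomes $H_*(\sM_T;K^{\otimes r})$. The terms of $\sG(K)$
are summands of sums of tensor powers, because $D_V$ is projective. So the target becomes the homology of
$(\sG(K)\otimes K^{\otimes r})_G$. By lemma~\ref{lem-cancel} this is $\sP(r)$ in degrees $<w_0$. The map to $\sP(r)$ sees only
the integrals of graphs with no edges. These are products of fiber integrals of powers of $a$, so the map is
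\eqref{eqn-kappa}. By proposition~\ref{prop-twisted} it is an isomorphism in degrees $<w_0$, for every $r$.

Suppose that the mapping cone of $\varphi$ has nonzero homology in some degree $m<w_0$. Take $m$ minimal and call the homology
group $W$. Then $(W\otimes K^{\otimes r})_G=0$ for all $r$. But $W$ is an extension of a submodule of $H_{m-1}(Y)$ by a
quotient of $H_m(\sG(K)\otimes C_*(\tilde A))$. The first is smooth and polynomial by lemma~\ref{lem-nilp}. The second is
smooth and polynomial because only boundedly many hairs occur in a given degree. So $W$ has a nonzero smooth polynomial
quotient, which contradicts proposition~\ref{prop-detect}. Hence $\varphi$ is a homology isomorphism in degrees $<w_0-1$.

We now pass to homotopy groups, using that $Y$ is nilpotent. By Stallings' theorem, $\pi_1Y\to\pi_1\Omega\bB$ is a
rationalization. By the comparison theorem, $\varphi$ remains a homology isomorphism in a slightly smaller range when $Y$ and
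$\tilde A$ are replaced by their universal covers. Let $\mathfrak l$ be Quillen's Lie model \cite{Quillen} of the universal
cover of $Y$. The map $(Z,b)$ gives a map from $\mathfrak l\otimes\RR$ to the product of $\fg(K)$ and an abelian Lie algebra.
Both sides are concentrated in positive degrees, and we have shown that the map is an isomorphism on Lie algebra homology
in a range. So it is a quasi-isomorphism in a slightly smaller range. \qed

\subsection{Back to genus zero}

\begin{thm}\label{thm-main}
For every $i\ge2$, with $w_0$ large enough, $Z$ and $b$ induce an isomorphism
\[ \pi_i(\sM)\otimes\RR\lra H_i(\GC_d(\pi))\oplus\GW_{i+1}(\ZZ[\pi])\otimes\RR . \]
\end{thm}

\proof Choose $k$ with $k(n-2)-d\ge i+2$. Then choose $w_0$ so that proposition~\ref{prop-stable} applies in degrees up to
$i+k+1$. We compare two cubes indexed by the subsets $T$ of $\{1,\dots,k\}$.

The first is $T\mapsto\sM_T$. The complement of $N_{\emptyset,g}$ in $N_{\{1,\dots,k\},g}$ is a disjoint union of $k$
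manifolds $W_t$. Each is built from $n$-handles, relative to its intersection with the boundary. By isotopy extension, the
homotopy fiber of $\sM_{T,g}\to\sM_{\{1,\dots,k\},g}$ is a union of components of the space of framed embeddings of
$\coprod_{t\notin T}W_t$ in $N_{\{1,\dots,k\},g}$, relative to the boundary. The multiple disjunction theorem \cite{GK} says
that the cube of these embedding spaces is $(k(n-2)-d+3)$-cartesian. The framings do not affect this, since they contribute
a cartesian cube. The bound does not depend on $g$. So
\[ \sM\lra\holim_{T\ne\emptyset}\,\sM_T \]
induces an isomorphism on $\pi_i$.

The second cube is $T\mapsto\fg(K_T)[1]$. Its total cofiber is spanned by graphs which have a hair from each of the $k$
strips. By \eqref{eqn-degree} these have degree at least $(n-1)k-d+3$. So the total fiber begins in degree $k(n-2)-d+3$, and
\[ \GC_d(\pi)\lra\holim_{T\ne\emptyset}\,\fg(K_T)[1] \]
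induces an isomorphism on $H_i$.

For a pointed space $X$ let $L(X)$ be the chain complex underlying Quillen's model of the universal cover, shifted so that
$H_jL(X)=\pi_j(X)\otimes\QQ$ for $j\ge2$. For a finite homotopy limit, the map $L(\holim)\to\holim\,L$ is a homology
isomorphism in degrees $\ge2$, by induction from the case of a pullback. There is a natural equivalence
$L(\MC(\fg))\simeq\fg[1]$. Proposition~\ref{prop-Z} therefore gives a map of cubes
\[ L(\sM_T)\otimes\RR\lra\fg(K_T)[1]~\oplus~L(\Omega\bB)\otimes\RR . \]
For $T\ne\emptyset$ it is a homology isomorphism in degrees up to $i+k+1$. So it induces an isomorphism on $H_i$ of the
homotopy limits over nonempty $T$. We have just identified these groups with the values at $T=\emptyset$. \qed

\section{Solid tori, long knots and hyperbolic manifolds}

\subsection{Homeomorphisms of a solid torus}
Let $P=S^1\times D^{d-4}\subset\RR^{d-3}$, so that $M=S^1\times D^{d-1}$ and $\pi=\ZZ$. The edge labels of $\Gamma$ modulo
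$\pi^V$ form the group $H^1(\Gamma;\ZZ)$. Let $\vartheta$ be a closed $1$-form on $P^+$ with period $1$. Evaluate $D_V$ on
$1$ and on
\[ \frac1w\sum_{v\in V}(\textup{valence}(v)-2)\,\vartheta_v~, \]
where $\vartheta_v$ denotes $\vartheta$ in the tensor factor $v$. Both are compatible with contracting an edge. They define a
map
\begin{equation}\label{eqn-split}
\GC_d(\ZZ)\lra\sB\oplus\sB[1] .
\end{equation}
It is a quasi-isomorphism graph by graph, since each component of $\map(\Gamma,S^1)$ is a homotopy circle. The summand of
$\sB$ where $c=0$ is Kontsevich's complex, a model for $\GC_d(1)$. It is finite dimensional in each degree.

Rationally, $\GW_j$ is the sum of the duality invariants in $K_j$ and the Wall group $L_{j+d}$; see \cite{Karoubi} and
\cite{BRW}. By Borel's computation and the Bass--Heller--Swan and Shaneson splittings, the duality invariants vanish for
$\ZZ$ and $\ZZ[\ZZ]$ when $j\ge2$, and for $j\ge3$
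\begin{equation}\label{eqn-GW}
\GW_j(\ZZ[\ZZ])\otimes\QQ\cong\big(\GW_j(\ZZ)\oplus\GW_{j-1}(\ZZ)\big)\otimes\QQ .
\end{equation}
For $j\geq2$ the group $\GW_j(\ZZ)\otimes\QQ$ is $\QQ$ if $4\mid j+d$, and zero otherwise.

\begin{thm}\label{thm-torus}
For $i\ge3$, the integrals with $c\neq0$ induce an isomorphism
\[ \pi_i\big(B\homeo_\partial(S^1\times D^{d-1})\big)\otimes\RR\lra H_i(\sB')\oplus H_{i-1}(\sB') . \]
\end{thm}

\proof Smoothing theory \cite[Essay V]{KS} identifies $\sM$ with a component of the moduli space of framed topological
manifolds. So there is a fiber sequence, on the relevant components,
\[ \homeo_\partial(M)\lra\map_\partial(M,\TOP(d))\lra\sM\lra B\homeo_\partial(M) . \]
Write $\sM^0$ for the analogue of $\sM$ for the disk. By the Alexander trick it is a component of $\Omega^d\TOP(d)$. Since
$M/\partial M\simeq S^d\vee S^{d-1}$, we have
\[ \pi_i\,\map_\partial(M,\TOP(d))\cong\pi_i\sM^0\oplus\pi_{i-1}\sM^0 . \]

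The first map in the fiber sequence, the derivative, is zero on homotopy groups. Indeed its restriction to a meridian disk
factors through the group of bounded homeomorphisms of $\RR\times D^{d-1}$ relative to the boundary, which is contractible
by scaling. Its other component factors through the contractible group $\homeo_\partial(D^d)$, by way of $M\subset D^d$. So
$\pi_iB\homeo_\partial(M)$ is the quotient of $\pi_i\sM$ by a subgroup $\pi_i\sM^0\oplus\pi_{i-1}\sM^0$.

The integrals with $c\ne0$ vanish on that subgroup. It is generated by families supported in $B\times D^3$, where $B\subset P$
is a ball of diameter $\varepsilon$ which is either fixed or translated once around the circle. For such families choose the
system of forms for the disk $B\times D^3$ and translate it along with $B$. Then no edge moves $p(x)$ by more than
$\varepsilon$. A cycle with at most $w_0$ edges cannot go around the circle, so only $c=0$ contributes.

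By theorem~\ref{thm-main} and \eqref{eqn-split}, the integrals with $c\ne0$ map $\pi_i\sM\otimes\RR$ onto
$H_i(\sB')\oplus H_{i-1}(\sB')$. By \eqref{eqn-GW} and theorem~\ref{thm-main} for the disk, the kernel has the same finite
dimension as $(\pi_i\sM^0\oplus\pi_{i-1}\sM^0)\otimes\RR$. So the two coincide. \qed

\begin{cor}\label{cor-knots}
For $i\ge3$, the group $\pi_i(\emb_\partial(D^{d-2},D^d))\otimes\RR$ at the unknot is isomorphic to
$H_i(\sB')\oplus H_{i-1}(\sB)$, plus one copy of $\RR$ if $i\ge d$ and $4\mid i+d$.
\end{cor}

\proof The space of normal framings of a long unknot is $\Omega^{d-2}\textup{O}(2)\simeq*$. So by isotopy extension, the
component of the unknot is the homotopy fiber of $B\diff_\partial(M)\to B\diff_\partial(D^d)$; compare \cite{LM}. That map has
a section, given by a disk in $M$.

The map $\pi_*\textup{O}(d)\to\pi_*\TOP(d)$ is rationally injective, because the Euler and rational Pontryagin classes are
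topological. By the preceding proof, the framings therefore inject rationally into $\pi_*\sM$ and $\pi_*\sM^0$. So the group
we want is, after tensoring with $\RR$, the quotient of $\pi_i\sM/\pi_i\sM^0$ by a copy of $\pi_{i+d-1}\textup{O}(d)$. The
first of these is $H_i(\sB')\oplus H_{i-1}(\sB)\oplus\GW_i(\ZZ)\otimes\RR$. The second has rank one if $4\mid i+d$ and $i<d$,
and rank zero otherwise. \qed

\begin{rem}
In loop order $2$ there are three graphs. The figure eight cancels against the dumbbell. The theta graph contributes the
coinvariants of $\Lambda^3\RR[t^{\pm1}]$ under translation and inversion of the exponents, with basis
$1\wedge t^a\wedge t^{a+b}$ for $0<a<b$. So the group in theorem~\ref{thm-torus} is this vector space for $i=d-3$ and $i=d-2$,
and it vanishes for all other $i$ with $3\le i<2d-6$.
\end{rem}

\subsection{Non-vanishing} \label{subsec-nonzero}

\begin{prop}
The group $H_{(\ell-1)(d-3)}(\sB')$ is infinite dimensional for every $\ell\ge2$.
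\end{prop}

\proof Trivalent graphs of loop order $\ell$ have degree $(\ell-1)(d-3)$ and are cycles. We construct linear forms on them
which vanish on boundaries. Fix distinct integers $c_0,\dots,c_\ell$ with sum zero. Consider the ribbon structures of genus
zero on $\Gamma$ for which the values of $c$ on the oriented faces are $c_0,\dots,c_\ell$. These values label the faces. By
Strebel's theorem, metric ribbon graphs of genus zero with $\ell+1$ labelled faces form an oriented manifold, the product of
the moduli space of pointed rational curves with $\RR_{>0}^{\ell+1}$. So each such ribbon structure orients $\RR^E$. Send
$(\Gamma,c,o)$ to the number of these structures, counted with signs by comparison with $o$. This form vanishes on boundaries,
because each cell of codimension one lies between two top cells.

Now take a $2$-connected planar trivalent graph with faces $f_0,\dots,f_\ell$. Define $c$ by $c(f_j)=c_j=mR^j$ for $j\ge1$,
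where $m\geq1$ and $R>2\ell+1$. In the basis $f_1,\dots,f_\ell$, the homology class of a face of any ribbon structure has
coefficients at most $\ell$ in absolute value. So a face with value $c_j$ is homologous to $f_j$ and contains all oriented
edges of $f_j$. Hence only the given ribbon structure contributes, and the form takes the value $\pm1$. The forms for
different $m$ are independent, since they are supported on classes $c$ of different divisibility. \qed

\begin{cor}
Let $X$ be a closed orientable hyperbolic manifold of even dimension $d\ge6$. For $i\ge3$, the group
$\pi_i(B\homeo(X))\otimes\RR$ has $H_i(\sB')\oplus H_{i-1}(\sB')$ as a direct summand. In particular it is infinite dimensional
for $i=j(d-3)$ and $i=j(d-3)+1$, for every $j\ge1$.
\end{cor}

\proof We follow an argument of Budney and Gabai \cite{BG}. Identify $M$ with a tube about a shortest closed geodesic
$\gamma$, and extend homeomorphisms by the identity. A homeomorphism in the identity component of $\homeo(X)$ lifts uniquely
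to a bounded equivariant homeomorphism of hyperbolic space. It descends to the quotient by $\langle\gamma\rangle$ and extends
by the identity to the boundary at infinity. The compactified quotient is $M$ with a collar attached. So we obtain a map from
the identity component of $\homeo(X)$ back to $\homeo_\partial(M)$.

A homeomorphism supported in the tube lifts to one supported in $M$ and in the other lifts of the tube. The closures of those
lifts are disjoint topological disks whose diameters tend to zero. The Alexander trick, applied in all of them at once, shows
that the composite is homotopic to the identity. Now apply theorem~\ref{thm-torus}. \qed

\end{document}
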